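\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sm}{\sqrt{\mu}}
\newcommand{\T}{\mathcal{T}_\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\B}{\mathcal{B}_\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title{Slip laws and sharp convergence rates in the hydrodynamic limit\\
of the stationary Boltzmann equation in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary hard-sphere Boltzmann equation with diffuse reflection in an arbitrary bounded Lipschitz domain of $\R^3$. The velocity and temperature of the wall belong only to $H^1\cap L^\infty$. Near every nondegenerate solution of the incompressible Navier--Stokes--Fourier system we construct a nonnegative kinetic solution, and we prove the sharp $O(\e)$ convergence rate in $L^2$, where $\e$ is the Knudsen number. We then show that the error divided by $\e$ converges strongly. The limit obeys the laws of viscous slip, thermal creep and temperature jump, with the coefficients of the flat half-space problem. Edges and corners contribute nothing at this order. The proof adapts the layer estimates and the duality method used by Q.~Xu for the homogenization of Stokes systems in Lipschitz domains. It needs neither a geometric correction of the Knudsen layer nor regularity of that layer at grazing velocities.
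\end{abstract}

\section{Introduction and main results}

The steady Navier--Stokes--Fourier system has been derived from the Boltzmann equation in smooth bounded domains in \cite{EGKM,OW1,WO}. Since Maxwell \cite{Max}, kinetic theory has also predicted the first correction to this limit: the gas slips along the wall, creeps along gradients of the wall temperature, and has a temperature jump at the wall. The systematic derivation of these laws \cite{Sone,Aoki} is formal and assumes a smooth wall, while the devices in which they are used usually have edges and corners. In this paper we justify the limit and its first correction in every bounded Lipschitz domain. The basic idea is taken from the work of Xu \cite{Xu} on periodic homogenization of Stokes systems, which builds on \cite{KLS,Shen,Sus}.

Let $\Omega\subset\R^3$ be a bounded connected Lipschitz domain with outward unit normal $n$. Write $e=-n$ and $\gamma_\pm=\{(x,v)\in\partial\Omega\times\R^3:\pm n\cdot v>0\}$. We consider
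\[
(\mathbf{B}_\e)\left\{
\begin{aligned}
v\cdot\nabla F_\e&=\e^{-1}Q(F_\e,F_\e)&&\text{in }\Omega\times\R^3,\\
F_\e&=M_w\int_{n\cdot v'>0}F_\e(x,v')\,n\cdot v'\,dv'&&\text{on }\gamma_-,\\
\textstyle\iint F_\e\,dv\,dx&=|\Omega|,
\end{aligned}\right.
\]
where $Q$ is the hard-sphere collision operator and
\[
M_w=\frac{1}{2\pi(1+\e\theta_w)^2}\exp\Big(-\frac{|v-\e u_w|^2}{2(1+\e\theta_w)}\Big).
\]
The wall data are assumed to satisfy
\begin{equation}\label{a:1}
(u_w,\theta_w)\in H^1(\partial\Omega;\R^4)\cap L^\infty(\partial\Omega;\R^4),\qquad u_w\cdot n=0\quad\text{a.e.}
\end{equation}
The limit system is
\[
(\mathbf{NS}_0)\left\{
\begin{aligned}
-\nu_*\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u&=0&&\text{in }\Omega,\\
-\kappa_*\Delta\theta+\tfrac52u\cdot\nabla\theta&=0&&\text{in }\Omega,\\
(u,\theta)&=(u_w,\theta_w)&&\text{on }\partial\Omega,
\end{aligned}\right.
\]
with the constants $\nu_*,\kappa_*>0$ given by \eqref{eq:iso}. We fix a weak solution $(u,\theta)\in H^1(\Omega;\R^4)$, $p\in L^2(\Omega)$, with $\int_\Omega p=0$. We assume that it is nondegenerate: for $U\in H^1_0(\Omega;\R^3)$ and $\Pi\in L^2(\Omega)$,
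\begin{equation}\label{a:2}
-\nu_*\Delta U+u\cdot\nabla U+U\cdot\nabla u+\nabla\Pi=0,\quad\dv U=0\qquad\Longrightarrow\qquad U=0.
\end{equation}
By the energy estimate this holds whenever $\|u\|_{L^3}$ is small. It places no restriction on $\theta_w$. Set
\[
\mu=(2\pi)^{-3/2}\exp(-|v|^2/2),\qquad \rho=\frac1{|\Omega|}\int_\Omega\theta-\theta,\qquad
f_0=\Big(\rho+u\cdot v+\theta\,\frac{|v|^2-3}{2}\Big)\sm .
\]
The norms in the following statement are explained at the end of this section.

\begin{thm}[Convergence rates]\label{thm:1.1}
Assume \eqref{a:1} and \eqref{a:2}. There are $\e_0,c_0,C>0$ such that for $0<\e<\e_0$ the problem $(\mathbf B_\e)$ has a solution $F_\e=\mu+\e\sm f_\e\geq0$ with $\|f_\e\|_6+\e^{1/2}\|f_\e\|_w\leq C$ and
\begin{equation}\label{pri:1.1}
\|f_\e-f_0\|_2\leq C\e .
\end{equation}
It is the only solution with $\|f_\e-f_0\|_3+\e\|f_\e\|_w\leq c_0$.
\end{thm}

The closest earlier result is due to Esposito, Guo, Kim and Marra \cite{EGKM}. They treat $C^3$ domains, walls at rest and small data, and they allow a small external force, which we do not. For smooth data they obtain the rate $O(\e^{1/2})$ in $L^2$. They explain that a more accurate estimate would call for a boundary layer expansion, and that such an expansion meets serious difficulties. Indeed the flat Knudsen layer is singular at grazing velocities, and Wu and Guo \cite{WG} showed for neutron transport that the classical expansion fails in $L^\infty$ even in a disk. Layers with a geometric correction give $L^\infty$ limits in smooth convex domains \cite{WO}, and the in-flow problem in smooth non-convex domains is treated in $L^2$ in \cite{OW1}. For domains with corners, Ouyang and Wu \cite{OW2} recently studied the linear neutron transport equation in polygons by means of wedge layers. We know of no earlier rate for the nonlinear Boltzmann equation in a domain with an edge.

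The second theorem identifies the error in \eqref{pri:1.1}. Define the bulk velocity $\e u_\e$ and the temperature $1+\e\theta_\e$ of the gas by
\[
\e u_\e\int F_\e\,dv=\int vF_\e\,dv,\qquad 3(1+\e\theta_\e)\int F_\e\,dv=\int|v-\e u_\e|^2F_\e\,dv .
\]

\begin{thm}[Slip laws]\label{thm:1.2}
Assume \eqref{a:1} and \eqref{a:2}. Then $(f_\e-f_0)/\e$ converges in the norm $\|\cdot\|_2$, and
\[
u_\e=u+\e u_1+o(\e),\qquad\theta_\e=\theta+\e\theta_1+o(\e)\qquad\text{in }L^2(\Omega).
\]
Here $(U,\Theta)=(u_1+\rho u,\ \theta_1+\rho\theta+|u|^2/3)$ is the unique very weak solution of
\[
(\mathbf{NS}_1)\left\{
\begin{aligned}
-\nu_*\Delta U+u\cdot\nabla U+U\cdot\nabla u+\nabla\Pi&=-\dv\langle\mathcal G,\hat A\rangle,\qquad\dv U=0,\\
-\kappa_*\Delta\Theta+\tfrac52(u\cdot\nabla\Theta+U\cdot\nabla\theta)&=-\dv\langle\mathcal G,\hat B\rangle
\end{aligned}\right.
\]
in $\Omega$, under the boundary conditions
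\begin{equation}\label{eq:slip}
\begin{aligned}
u_1&=\sigma_1\big[(\nabla u+\nabla u^T)e\big]_{\tan}+\sigma_2\nabla_{\tan}\theta_w,\\
\theta_1&=\sigma_3\,\partial_e\theta+\sigma_4\,e\cdot\partial_eu
\end{aligned}
\qquad\text{on }\partial\Omega .
\end{equation}
The numbers $\sigma_1,\dots,\sigma_4$ are the absolute constants defined by the half-space problem in \eqref{eq:sigma}.
\end{thm}

The terms $\langle\mathcal G,\hat A\rangle$ and $\langle\mathcal G,\hat B\rangle$ are the polynomials in $(\rho,u,\theta,\nabla u,\nabla\theta)$ that arise in the Hilbert expansion; see \eqref{eq:f1}. The gradients in \eqref{eq:slip} are boundary limits, which belong to $L^2(\partial\Omega)$. For this reason $(\mathbf{NS}_1)$ is understood by transposition (Definition \ref{def:vw}). When the wall is at rest, the conclusion takes a simple form.

\begin{cor}[Thermal creep]\label{cor:1.3}
Let $u_w=0$, and let $\theta_w\in H^1(\partial\Omega)\cap L^\infty(\partial\Omega)$ be arbitrary. Then $\e^{-2}\int vF_\e\,dv$ converges in $L^2(\Omega)$ to the very weak solution of
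\[
-\nu_*\Delta U+\nabla\Pi=0,\quad\dv U=0\quad\text{in }\Omega,\qquad U=\sigma_2\nabla_{\tan}\theta_w\quad\text{on }\partial\Omega .
\]
If $\theta_w$ is not constant, then $\lim_{\e\to0}\e^{-1}\|f_\e-f_0\|_2>0$. Hence \eqref{pri:1.1} is sharp.
\end{cor}

The conditions \eqref{eq:slip} are those of the formal theory \cite{Sone,Aoki}, where the coefficients are computed numerically. We prove nothing about their values. In a different regime, with temperature variations independent of $\e$, Esposito, Guo, Marra and Wu \cite{EGMW} justified the creep condition for the leading-order velocity in $C^3$ domains. Their proof already uses dual Stokes and Poisson problems, Hardy's inequality and a cut-off of grazing velocities. These devices reappear below.

Our argument rests on three tools. The first is the ``layer type'' and ``co-layer type'' estimates of \cite{Xu,Shen}, which come from non-tangential maximal functions. They show that a first-order corrector, cut off at distance $\e$ from the wall, leaves a residual of size $\e^{1/2}$, although $\nabla^2u$ need not be square integrable. The second is Theorem \ref{thm:coer}, which takes the place of the $H^1_0$ energy estimate in homogenization. It is proved by extension by zero and smoothing at scale $\e$, and it avoids the $W^{2,q}$ elliptic estimates used in \cite{EGKM}, which fail in Lipschitz domains. The third is the duality method of \cite{Sus,Xu}: the adjoint problem is expanded as well, and two errors of size $\e^{1/2}$ are multiplied. The weighted estimates of \cite{Xu} would leave a factor $\ln(1/\e)$ here. We remove it by a cancellation that follows from the isotropy of the collision operator (Lemma \ref{lem:burnett}).

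Duality also explains why Theorem \ref{thm:1.2} needs no regularity of the Knudsen layer. It is enough to improve one of the two errors from $O(\e^{1/2})$ to $o(\e^{1/2})$. For this purpose the true layer can be replaced by an approximation in an $L^2$ graph norm that is smooth in the space variables.

Section 2 collects facts on the collision operator, traces and the fluid equations. Section 3 proves uniform estimates for the linear kinetic problem. Section 4 contains the duality lemma and the construction of $F_\e$. Theorem \ref{thm:1.1} is proved in Section 5, and Theorem \ref{thm:1.2} and its corollary in Section 6.

The following notation is used throughout.
\begin{itemize}
\item $\nabla$ acts on $x$, repeated indices are summed, and $\partial_e=e\cdot\nabla$.
\item $\delta(x)=\operatorname{dist}(x,\partial\Omega)$ and $\Sigma_t=\{x\in\Omega:\delta(x)>t\}$. We fix a smooth nondecreasing function $\eta$ with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$, and set $\eta_\e=\eta(\delta/\e)$.
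\item $\langle f,g\rangle=\int fg\,dv$ and $(f,g)=\int_\Omega\langle f,g\rangle dx$. The mass of $f$ is $(f,\sm)$.
\item $\nu(v)\approx1+|v|$ is the collision frequency. The spaces $L^2_\nu$ and $L^2_{1/\nu}$ have the norms $|f|_\nu=\langle\nu f,f\rangle^{1/2}$ and $|f|_{1/\nu}=\langle\nu^{-1}f,f\rangle^{1/2}$.
\item $\|f\|_q$ is the norm of $L^q(\Omega;L^2_\nu)$, or of $L^q(\Omega)$ for a function of $x$ alone. The same convention applies to $\|f\|_{L^2(O)}$ for $O\subset\Omega$. The norm of $L^2(\Omega;L^2_{1/\nu})$ is $\|f\|_{1/\nu}$.
\item $w=(1+|v|)^4$, and $\|f\|_w$ is the essential supremum of $w|f|$.
\item $d\gamma=|n\cdot v|\,dv\,dS$, and $|f|_\gamma$ is the $L^2(d\gamma)$ norm on the part of $\gamma_+\cup\gamma_-$ where $f$ is defined.
\item For $\Phi\in L^2(\Omega)$, extended by zero, $[\Phi]_\e=\|\Phi\|_{H^{-1}(\R^3)}^{1/2}\|\Phi\|_2^{1/2}+\e^{1/2}\|\Phi\|_2$. Here $\e=0$ is allowed.
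\end{itemize}
Constants may depend on $\Omega$, the wall data and $(u,\theta)$. They do not depend on $\e$ unless this is indicated, and $\e$ is always taken sufficiently small.

\section{Preliminaries}

\subsection{The collision operator and the correctors}

Set $\Gamma(f,g)=(2\sm)^{-1}[Q(\sm f,\sm g)+Q(\sm g,\sm f)]$ and $Lf=-2\Gamma(\sm,f)$. Let $P$ be the orthogonal projection onto $\ker L$, and write
\[
Pf=\Big(a+b\cdot v+c\,\frac{|v|^2-3}{2}\Big)\sm,\qquad f^\perp=f-Pf .
\]
For $V=(b,c)\in\R^3\times\R$ define
\[
V^\sharp=\Big(b\cdot v+c\,\frac{|v|^2-5}{2}\Big)\sm,\qquad V^\flat=\Big(b\cdot v+c\,\frac{|v|^2-3}{3}\Big)\sm .
\]
Thus $Pf=(a+c)\sm+(b,c)^\sharp$, $\langle V^\sharp,\Phi^\flat\rangle=V\cdot\Phi$ and $\langle\sm,\Phi^\flat\rangle=0$.

We use the following classical facts; see \cite{CIP,Guo}. The operators $L$ and $\Gamma$ commute with the action of $O(3)$. The operator $L:L^2_\nu\to L^2_{1/\nu}$ is bounded and symmetric, and $|f^\perp|_\nu^2\leq C\langle Lf,f\rangle$. One has $L=\nu-K$ and $K=K_2-K_1$, where $K_2$ is the linearized gain term. The kernels of $K_1$ and $K_2$ are nonnegative and bounded by $C|v-v'|^{-1}\exp(-|v-v'|^2/10)$. Hence
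\begin{equation}\label{pri:K}
\|K_if\|_w\leq C\|f\|_w,\qquad\sup_v|Kf|\leq C\langle f,f\rangle^{1/2}.
\end{equation}
Moreover $P\Gamma=0$ and
\begin{equation}\label{pri:Gamma}
|\Gamma(f,g)|_{1/\nu}\leq C|f|_\nu|g|_\nu,\qquad\|\nu^{-1}\Gamma(f,g)\|_w\leq C\|f\|_w\|g\|_w .
\end{equation}
These two bounds also hold for the gain part of $\Gamma$. Finally \cite{BGL},
\begin{equation}\label{eq:BGL}
2\Gamma(f,g)=L(fg/\sm)\qquad\text{for }f,g\in\ker L .
\end{equation}

The functions $A_{ij}=(v_iv_j-\frac13|v|^2\delta_{ij})\sm$ and $B_i=\frac12v_i(|v|^2-5)\sm$ are orthogonal to $\ker L$. The correctors $\hat A,\hat B\in L^2_\nu$ are the solutions of $L\hat A=A$, $L\hat B=B$ that are orthogonal to $\ker L$. Put $I_{ijkl}=\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\frac23\delta_{ij}\delta_{kl}$. By isotropy, $\hat A$ is even and orthogonal to radial functions, $\hat B$ is odd, and
\begin{equation}\label{eq:iso}
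\langle A_{ij},\hat A_{kl}\rangle=\nu_*I_{ijkl},\qquad\langle B_i,\hat B_j\rangle=\kappa_*\delta_{ij},\qquad\langle\hat A_{ij},v_k\hat B_l\rangle=\beta I_{ijkl}
\end{equation}
for some $\beta\in\R$. A computation of Gaussian moments gives, for $f,f'\in\ker L$,
\begin{equation}\label{eq:mom}
\langle ff'/\sm,A_{ij}\rangle=I_{ijkl}b_kb_l',\qquad\langle ff'/\sm,B\rangle=\tfrac52(cb'+c'b).
\end{equation}

\subsection{Traces and the equation for the fluctuation}

Fix $v\neq0$ and apply the area formula to the projection of $\partial\Omega$ onto $v^\perp$, whose Jacobian is $|n\cdot v|/|v|$. It shows that almost every line parallel to $v$ meets $\partial\Omega$ at finitely many points, transversally, and avoids any given null set of $\partial\Omega$. A function with $f,v\cdot\nabla f\in L^2$ is absolutely continuous on almost all the resulting segments. This defines its trace and justifies Duhamel's formula. Let
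\[
\E_2=\{f:\|f\|_2+\|v\cdot\nabla f\|_{1/\nu}+|f|_\gamma<\infty\},\qquad
\E_\infty=\{f:\|f\|_w+\|\nu^{-1}v\cdot\nabla f\|_w<\infty\}.
\]
The trace of $f\in\E_\infty$ satisfies $w|f|\leq\|f\|_w$, so $\E_\infty\subset\E_2$. Also $H^1(\Omega;L^2_\nu)\subset\E_2$. Integration along the lines gives Green's formula
\begin{equation}\label{eq:green}
(v\cdot\nabla f,g)+(f,v\cdot\nabla g)=\int_{\gamma_+}fg\,d\gamma-\int_{\gamma_-}fg\,d\gamma,\qquad f,g\in\E_2 .
\end{equation}
Define
\[
\T=v\cdot\nabla+\e^{-1}L,\qquad Jf=\sqrt{2\pi}\int_{n\cdot v>0}f\sm\,n\cdot v\,dv,\qquad\D f=(f-\sm Jf)\big|_{\gamma_-},
\]
and note that $J\sm=1$. Write $M_w/\sqrt{2\pi}=\mu+\e\sm\,m_\e$. By \eqref{a:1} and Taylor's formula, $\int_{n\cdot v<0}m_\e\sm\,n\cdot v\,dv=0$ and
\begin{equation}\label{eq:m}
m_\e=m_0+\e m_1+O(\e^2)\quad\text{in }\|\cdot\|_w,\qquad m_0=\big(u_w\cdot v+\theta_w(\tfrac12|v|^2-2)\big)\sm=\D f_0 .
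\end{equation}
By a solution of $(\mathbf B_\e)$ we mean $F=\mu+\e\sm f$, where $f\in\E_\infty$ and
\begin{equation}\label{pde:f}
\T f=\Gamma(f,f),\qquad\D f=m_\e(1+\e Jf),\qquad(f,\sm)=0 .
\end{equation}

\subsection{Non-tangential maximal functions and layer estimates}

Let $(Y)^*(x_0)=\sup\{|Y(x)|:|x-x_0|\leq N_0\delta(x)\}$ for $x_0\in\partial\Omega$, with $N_0$ large. Denote by $\mathscr Y$ the class of sums $Y'+Y''$, where $Y'\in H^1(\Omega)$, and $Y''$ is continuous in $\Omega$, has non-tangential limits a.e., and satisfies $(Y'')^*\in L^2(\partial\Omega)$. Such a sum has boundary values in $L^2(\partial\Omega)$.

For $\Phi=(\Phi_1,\Phi_2)$ and $\Psi=(\psi,\tau)$ with values in $\R^3\times\R$, consider
\begin{equation}\label{pde:stokes}
-\nu_*\Delta\psi+\nabla q=\Phi_1,\quad\dv\psi=0,\quad-\kappa_*\Delta\tau=\Phi_2\quad\text{in }\Omega,\qquad\Psi=g\quad\text{on }\partial\Omega,
\end{equation}
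with $\int_\Omega q=0$. We assume that $g\in H^1(\partial\Omega)$ and that its vector part has zero total flux. We use the solvability of the $L^2$ regularity problem in the following form. If $\Phi=0$, then $Y=(\nabla\Psi,q)$ satisfies
\begin{equation}\label{pri:FKV}
\|(Y)^*\|_{L^2(\partial\Omega)}\leq C\|g\|_{H^1(\partial\Omega)},
\end{equation}
it has non-tangential limits a.e., and the tangential part of the limit of $\nabla\Psi$ is $\nabla_{\tan}g$. See \cite{FKV,Ver}, and \cite{MW,MT} for domains of arbitrary topology. The next lemma is a version of the layer and co-layer estimates of \cite{Xu}, and is proved by the same splitting.

\begin{lemma}\label{lem:layer}
Let $(\Psi,q)$ be the weak solution of \eqref{pde:stokes} and $Y=(\nabla\Psi,q)$. If $\Phi\in L^{3/2}(\Omega)$, then
\begin{equation}\label{pri:32}
\|Y\|_3\leq C\big\{\|\Phi\|_{3/2}+\|g\|_{H^1(\partial\Omega)}\big\}.
\end{equation}
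If $\Phi\in L^2(\Omega)$, then $Y\in\mathscr Y$ and, for $0<t\leq1$,
\begin{align}
\|Y\|_3+t^{-1/2}\|Y\|_{L^2(\Omega\setminus\Sigma_t)}&\leq C\big\{[\Phi]_0+\|g\|_{H^1(\partial\Omega)}\big\},\label{pri:layer}\\
t^{1/2}\|\nabla Y\|_{L^2(\Sigma_t)}&\leq C\big\{[\Phi]_t+\|g\|_{H^1(\partial\Omega)}\big\}.\label{pri:colayer}
\end{align}
For fixed data, the left-hand side of \eqref{pri:colayer} tends to $0$ as $t\to0$.
\end{lemma}

\begin{proof}
Let $(\Psi',q')$ be the volume potential of $\Phi1_\Omega$, and let $Y'=(\nabla\Psi',q')$. By the Calder\'on--Zygmund theorem, $\|Y'\|_{W^{1,r}(\Omega)}\leq C\|\Phi\|_r$ for $r=3/2,2$. Also $\|\Psi'\|_2+\|Y'\|_2\leq C\|\Phi\|_{H^{-1}(\R^3)}$. The space $W^{1,3/2}(\Omega)$ embeds into $L^3(\Omega)$ and has traces in $L^2(\partial\Omega)$. For $r=2$, interpolation and integration along vertical segments in boundary charts give
\[
\|Y'\|_3^2+\|Y'\|^2_{L^2(\partial\Omega)}+t^{-1}\|Y'\|^2_{L^2(\Omega\setminus\Sigma_t)}\leq C\|Y'\|_2\|Y'\|_{H^1(\Omega)}\leq C[\Phi]_0^2 .
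\]
So $Y'$ satisfies all the assertions. By \eqref{pri:FKV}, the difference $Y''=Y-Y'$ satisfies
\[
\|(Y'')^*\|_{L^2(\partial\Omega)}\leq C\|g\|_{H^1(\partial\Omega)}+C\min\{\|\Phi\|_{3/2},[\Phi]_0\}.
\]
Its layer estimate follows by integration along vertical segments.

Let $s(\lambda)$ be the surface measure of $\{(Y'')^*>\lambda\}$. If $|Y''(x)|>\lambda$, this set contains a surface ball of radius comparable to $\delta(x)$, so $\delta(x)\leq Cs(\lambda)^{1/2}$. Thus $|\{|Y''|>\lambda\}|\leq Cs(\lambda)^{3/2}$. Since $\lambda s(\lambda)^{1/2}\leq\|(Y'')^*\|_{L^2(\partial\Omega)}$, we get $\|Y''\|_3\leq C\|(Y'')^*\|_{L^2(\partial\Omega)}$.

The components of $Y''$ are biharmonic. Hence $|\nabla Y''(x)|\leq C\omega(x)/\delta(x)$, where $\omega(x)$ is the oscillation of $Y''$ on $B(x,\delta(x)/2)$. In a chart, let $x$ lie at height $h$ above $x_0\in\partial\Omega$. Then $\omega(x)=\omega(x_0,h)\leq2(Y'')^*(x_0)$, and $\omega(x_0,h)\to0$ as $h\to0$ for a.e.\ $x_0$. The chart contributes at most
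\[
C\int\!\!\int_{s>1}s^{-2}\omega(x_0,ts)^2\,ds\,dS(x_0)
\]
to $t\|\nabla Y''\|^2_{L^2(\Sigma_t)}$. This proves \eqref{pri:colayer}, and dominated convergence gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:twoscale}
Let $Y\in\mathscr Y$ be vector valued. Let $\mathcal F(z,x,\xi,y)$ be continuous, vanish for $z\geq z_0$, and satisfy $|\mathcal F|\leq C(1+|y|^2)$ for $|\xi|\leq1$. Then
\[
\lim_{\e\to0}\frac1\e\int_\Omega\mathcal F(\delta/\e,x,\nabla\delta,Y)\,dx=\int_{\partial\Omega}\int_0^\infty\mathcal F(z,x,e,Y)\,dz\,dS .
\]
\end{lemma}

\begin{proof}
By a partition of unity we may work above a Lipschitz graph $x_3=\vartheta(x')$. Substitute $x=(x',\vartheta(x')+\e s)$. Only a bounded range of $s$ contributes. If $\vartheta$ is differentiable at $x'$, the dilated domains converge to a half-space. Thus $\delta(x)/\e\to z:=s(1+|\nabla\vartheta|^2)^{-1/2}$, and the unit vector from any nearest boundary point to $x$ tends to $e$. This vector equals $\nabla\delta(x)$ a.e. For a.e.\ $x'$, $Y(x)$ tends to the boundary value of $Y$, and its supremum over the vertical segment is square integrable in $x'$. Dominated convergence and $ds\,dx'=dz\,dS$ finish the proof.
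\end{proof}

\subsection{The first-order terms and the linearized fluid system}

Since $u\cdot\nabla(u,\theta)\in L^{3/2}$, the estimate \eqref{pri:32} gives $(u,\theta)\in W^{1,3}(\Omega)$. Hence $u\cdot\nabla(u,\theta)\in L^2$, all of Lemma \ref{lem:layer} applies, and quadratic expressions in $(\rho,u,\theta)$ belong to $H^1(\Omega)$. Define
\begin{equation}\label{eq:f1}
\begin{gathered}
f_Q=\tfrac12(f_0^2/\sm)^\perp,\qquad f_1=-\hat A:\nabla u-\hat B\cdot\nabla\theta+f_Q+(p+\tfrac13|u|^2)\sm,\\
\mathcal G=2\Gamma(f_0,f_1)-v\cdot\nabla f_Q .
\end{gathered}
\end{equation}
We have $v\cdot\nabla f_0=A:\nabla u+B\cdot\nabla\theta$. By \eqref{eq:BGL}--\eqref{eq:mom} and $(\mathbf{NS}_0)$,
\begin{equation}\label{eq:hilbert}
Lf_1=\Gamma(f_0,f_0)-v\cdot\nabla f_0,\qquad P(v\cdot\nabla f_1)=0 .
\end{equation}
Indeed $\langle vf_1,\sm\rangle=0$, and the moments of $v\cdot\nabla f_1$ against $v\sm$ and $\frac12(|v|^2-5)\sm$ are the left-hand sides of the momentum and heat equations.

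From now on $\Phi\in L^2(\Omega;\R^4)$, and $(\Psi,q)$ denotes the solution of \eqref{pde:stokes} with $g=0$. Set
\[
\phi_1=\hat A:\nabla\psi+\hat B\cdot\nabla\tau-q\sm,\qquad\phi_a=\Psi^\sharp+\e\eta_\e\phi_1 .
\]
The same computation gives
\begin{equation}\label{eq:hilbert*}
L\phi_1=v\cdot\nabla\Psi^\sharp,\qquad P(v\cdot\nabla\phi_1)=-\Phi^\flat .
\end{equation}
Both $f_1$ and $\phi_1$ take values in a fixed finite-dimensional subspace of $L^2_\nu$, with coefficients in $\mathscr Y$. Lemma \ref{lem:layer} and Poincar\'e's inequality along vertical segments yield, for small $t$,
\begin{gather}
\|f_1\|_3+t^{-1/2}\|f_1\|_{L^2(\Omega\setminus\Sigma_t)}\leq C,\qquad\|\nabla f_1\|_{L^2(\Sigma_\e)}=o(\e^{-1/2}),\label{pri:f1}\\
\begin{gathered}
\|\phi_1\|_3+t^{-1/2}\|\phi_1\|_{L^2(\Omega\setminus\Sigma_t)}+t^{-3/2}\|\Psi\|_{L^2(\Omega\setminus\Sigma_t)}\leq C[\Phi]_0,\\
\|\nabla\phi_1\|_{L^2(\Sigma_\e)}\leq C\e^{-1/2}[\Phi]_\e .
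\end{gathered}\label{pri:phi1}
\end{gather}
Since $g=0$ and $\dv\psi=0$, the boundary values satisfy
\begin{equation}\label{eq:normal}
\partial_i\Psi=e_i\,\partial_e\Psi,\qquad e\cdot\partial_e\psi=0\qquad\text{a.e.\ on }\partial\Omega .
\end{equation}

For $V=(U,\Theta)\in L^2(\Omega;\R^4)$ define $\K V$ by
\begin{equation}\label{eq:K}
\int_\Omega\K V\cdot\Phi=\big(2\Gamma(f_0,V^\sharp),\phi_1\big)=\int_\Omega(u\otimes U+U\otimes u):\nabla\psi+\tfrac52(\Theta u+\theta U)\cdot\nabla\tau .
\end{equation}
The second equality follows from \eqref{eq:BGL} and \eqref{eq:mom}. Hardy's inequality gives
\begin{equation}\label{pri:hardy}
\|W\|_{L^2(\Omega\setminus\Sigma_t)}\leq Ct\|\nabla W\|_2\qquad\text{for }W\in H^1_0(\Omega).
\end{equation}
Combining this with H\"older's inequality for the exponents $6,2,3$, we obtain
\begin{equation}\label{pri:Kcut}
\Big|\big(2\Gamma(f_0,W^\sharp),\eta_\e\phi_1\big)-\int_\Omega\K W\cdot\Phi\Big|\leq C\e\|\nabla W\|_2[\Phi]_0\qquad\text{for }W\in H_0^1(\Omega;\R^4).
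\end{equation}

\begin{lemma}\label{lem:K}
The operator $\K$ is compact on $L^2(\Omega;\R^4)$, and $I-\K$ is invertible.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:layer}, $|\int\K V\cdot\Phi|\leq C\|V\|_2\min\{[\Phi]_0,\|\Phi\|_{3/2}\}$. The embedding $L^2(\Omega)\subset H^{-1}(\R^3)$ is compact, so the adjoint of $\K$ is compact. Suppose $V=\K V$. Then $V\in L^3$, so the products $u\otimes U$, $\Theta u$ and $\theta U$ lie in $L^2$. By \eqref{eq:K}, $\K V$ is the $H^1_0$ solution of \eqref{pde:stokes} with sources $-\dv(u\otimes U+U\otimes u)$ and $-\frac52\dv(\Theta u+\theta U)$. Now \eqref{a:2} gives $U=0$, and testing the heat equation with $\Theta$ gives $\Theta=0$. The Fredholm alternative applies.
\end{proof}

\begin{definition}\label{def:vw}
Let $(U_s,\Theta_s)\in L^2(\partial\Omega)$ be the sum of the right-hand side of \eqref{eq:slip} and $(\rho u_w,\ \rho\theta_w+|u_w|^2/3)$. We call $V=(U,\Theta)\in L^2(\Omega;\R^4)$ a very weak solution of $(\mathbf{NS}_1)$ and \eqref{eq:slip} if, for all $\Phi\in L^2(\Omega;\R^4)$,
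\begin{equation}\label{eq:vw}
\int_\Omega(V-\K V)\cdot\Phi=(\mathcal G,\phi_1^\perp)+\int_{\partial\Omega}\big(\nu_*U_s\cdot\partial_e\psi+\kappa_*\Theta_s\,\partial_e\tau\big)\,dS .
\end{equation}
\end{definition}

This is the identity obtained by testing $(\mathbf{NS}_1)$ with $\Psi$ and using $U_s\cdot n=0$. By Lemmas \ref{lem:layer} and \ref{lem:K} it has exactly one solution.

\section{Uniform estimates for the linear problem}

We measure residuals by
\[
\|g\|_*=\|g\|_{1/\nu}+\frac1\e\sup_{W\in H_0^1,\ \|\nabla W\|_2\leq1}|(g,W^\sharp)|,\qquad\Lambda(f)=\|\T f\|_*+\e^{-1/2}|\D f|_\gamma .
\]
By \eqref{pri:hardy},
\begin{equation}\label{pri:star}
\|g\|_*\leq\|g\|_{1/\nu}+C\ell\|Pg\|_{1/\nu}\qquad\text{if }Pg=0\text{ in }\Sigma_{\ell\e}.
\end{equation}
For $f,g\in\E_2$ let
\[
\B[g,f]=\frac1\e\Big\{(\T g,f)+\int_{\gamma_-}(\D g)f\,d\gamma\Big\}.
\]
On $\gamma_+$ the map $f\mapsto\sm Jf$ is an orthogonal projection, and $\sm Jf$ has the same norm on $\gamma_+$ and on $\gamma_-$. Hence \eqref{eq:green} gives
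\begin{equation}\label{eq:energy}
\B[f,\sm]=0,\qquad\B[f,f]=\e^{-2}(Lf,f)+(2\e)^{-1}|f-\sm Jf|_\gamma^2,
\end{equation}
where the last norm is taken over $\gamma_+\cup\gamma_-$. We write $\check f(x,v)=f(x,-v)$.

\begin{thm}\label{thm:coer}
Every $f\in\E_2$ has a decomposition $f=k\sm+W^\sharp+h$, with $k\in\R$ and $W\in H^1_0(\Omega;\R^4)$, such that
\begin{gather}
\|\nabla W\|_2+\e^{-1}\|h\|_2+\e^{-1/2}|f-k\sm|_\gamma\leq C\Lambda(f),\label{pri:coer}\\
|k|\leq C\big\{\|W\|_2+\|h\|_2+|(f,\sm)|\big\}.\label{pri:k}
\end{gather}
Moreover, $|\B[g,\check f]|\leq C\Lambda(g)\Lambda(f)$ for all $g\in\E_2$.
\end{thm}

\begin{proof}
Put $f'=f-\sm Jf$ on the boundary, and $D=\e^{-1}\|f^\perp\|_2+\e^{-1/2}|f'|_\gamma+\Lambda(f)$. Then $\|v\cdot\nabla f\|_{1/\nu}\leq CD$. We first prove \eqref{pri:coer} with $D$ in place of $\Lambda(f)$.

\emph{Step 1: velocity and temperature.} Let $\chi$ be one of the functions $A_{ij},B_i$, and let $\varphi\in H^1(\R^3)$. Since $\langle v\sm,\chi\rangle=0$, the term $\sm Jf$ drops out of Green's formula, and
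\[
\int_\Omega\nabla\varphi\cdot\langle vPf,\chi\rangle=-\int_\Omega\nabla\varphi\cdot\langle vf^\perp,\chi\rangle-(v\cdot\nabla f,\varphi\chi)+\int_{\partial\Omega}\varphi\,\langle(n\cdot v)f',\chi\rangle\,dS .
\]
By the trace inequality $\e^{1/2}\|\varphi\|_{L^2(\partial\Omega)}\leq C(\|\varphi\|_2+\e\|\nabla\varphi\|_2)$, the right-hand side is at most $CD(\|\varphi\|_2+\e\|\nabla\varphi\|_2)$. On the left, $\langle v_lPf,B_i\rangle=\frac52c\,\delta_{il}$ and $\langle v_lPf,A_{ij}\rangle=I_{ijkl}b_k$. Extend $V=(b,c)$ by zero, and denote the Fourier transform by $\mathscr F$. Since $\sum_{ij}|I_{ijkl}y_k\xi_l|^2\geq2|y|^2|\xi|^2$ for $y\in\mathbb C^3$ and $\xi\in\R^3$, Plancherel's theorem gives
\[
\int_{\R^3}\frac{|\xi|^2}{1+\e^2|\xi|^2}\,|\mathscr FV(\xi)|^2\,d\xi\leq CD^2 .
\]
Let $S_\e$ be convolution with a standard mollifier supported in $B(0,\e)$. It follows that
\[
\|\nabla S_\e V\|_{L^2(\R^3)}+\e^{-1}\|V-S_\e V\|_{L^2(\R^3)}\leq CD .
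\]
The function $S_\e V$ vanishes at distance greater than $\e$ from $\Omega$. Poincar\'e's inequality on vertical segments of length $C\e$ therefore gives $\|S_\e V\|_{L^2(\Omega\setminus\Sigma_{2\e})}\leq C\e D$. Thus $W=\eta_\e S_\e V\in H_0^1(\Omega)$ satisfies $\|\nabla W\|_2+\e^{-1}\|V-W\|_2\leq CD$.

\emph{Step 2: pressure.} For $X\in H^1_0(\Omega;\R^3)$,
\[
\int_\Omega(a+c)\dv X=-(\T f,X\cdot v\sm)-\int_\Omega\nabla X:\langle A,f^\perp\rangle,
\]
and the right-hand side is at most $C\e D\|\nabla X\|_2$. In a Lipschitz domain every $L^2$ function of mean zero is the divergence of such an $X$, with a bound. Hence $\|a+c-k\|_2\leq C\e D$, where $k$ is the mean of $a+c$. So $h=f^\perp+(a+c-k)\sm+(V-W)^\sharp$ satisfies $\|h\|_2\leq C\e D$.

\emph{Step 3: the trace.} Put $\bar f=f-k\sm=W^\sharp+h$. By \eqref{pri:hardy}, $\|\bar f\|_{L^2(\Omega\setminus\Sigma_{2\e})}\leq C\e D$. Choose a smooth vector field $X$ with $X\cdot n\geq1$ a.e.\ on $\partial\Omega$. Apply \eqref{eq:green} to $\bar f$ and $(1-\eta_\e)(X\cdot v)1_{|v|\leq1}\bar f$. This gives
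\[
\int_{\partial\Omega}\int_{|v|\leq1}(n\cdot v)(X\cdot v)\bar f^2\,dv\,dS\leq C\e^{-1}(\e D)^2+C(\e D)D\leq C\e D^2 .
\]
On the boundary $\bar f=\sm J\bar f+f'$, and $\int_{|v|\leq1}(n\cdot v)(X\cdot v)\mu\,dv$ is a positive multiple of $X\cdot n$. By Young's inequality the left-hand side is at least $C^{-1}\|J\bar f\|^2_{L^2(\partial\Omega)}-C|f'|_\gamma^2$. Hence $|\bar f|_\gamma\leq C\e^{1/2}D$.

\emph{Step 4.} Let $N$ denote the left-hand side of \eqref{pri:coer}. We have shown that $N\leq CD$. The definition of $\Lambda$ and $\B[g,\sm]=0$ give $|\B[g,f]|+|\B[g,\check f]|\leq2\Lambda(g)N$. By \eqref{eq:energy},
\[
N^2\leq CD^2\leq C\B[f,f]+C\Lambda(f)^2\leq C\Lambda(f)N+C\Lambda(f)^2 .
\]
This proves \eqref{pri:coer} and the bilinear bound. Taking the mass of the decomposition gives \eqref{pri:k}.
\end{proof}

The next lemma is the $L^2$--$L^\infty$ argument of Guo \cite{Guo}. We give a proof that uses only the interior cone condition.

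\begin{lemma}\label{lem:infty}
Let $t,\lambda\in[0,1]$, and let $f\in\E_\infty$ satisfy
\begin{equation}\label{pde:tl}
v\cdot\nabla f+\e^{-1}(\nu+\lambda-tK)f=g,\qquad\D f=r .
\end{equation}
Then $\|f\|_w\leq C\{\e\|\nu^{-1}g\|_w+\|r\|_w+M_2\}$, where $M_2=\sup_{x\in\R^3}\e^{-3/2}\|f\|_{L^2((B(x,\e)\cap\Omega)\times\R^3;\,dx\,dv)}$.
\end{lemma}

\begin{proof}
Let $M=\|f\|_w$ and $D_0=\e\|\nu^{-1}g\|_w+\|r\|_w$. Take a Borel representative with $w|f|\leq M$ everywhere, extend it by zero, and set
\[
\mathcal I(x,v)=\int_0^\infty\exp(-\nu(v)s)\,|Kf|(x-\e sv,v)\,ds .
\]
By \eqref{pri:K}, $w\mathcal I\leq CM/\nu$. We claim that for each $\alpha>0$,
\begin{equation}\label{f:I}
\sup_{x\in\R^3}\|\mathcal I(x,\cdot)\|_{L^2(\R^3)}\leq\alpha M+C_\alpha M_2 .
\end{equation}
For large $N$, the regions $|v|>N$, $s<1/N$ and $s>N$ contribute at most $\alpha M$. For $1/N\leq s\leq N$, the bound \eqref{pri:K} and the substitution $y=x-\e sv$ give
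\[
\int_{|v|\leq N}|Kf|^2(x-\e sv,v)\,dv\leq\frac{C}{(\e s)^3}\int_{B(x,\e sN)}\langle f,f\rangle(y)\,dy\leq C_NM_2^2 .
\]
Minkowski's inequality now yields \eqref{f:I}.

Let $s_b(x,v)$ be the first $s>0$ with $x-\e sv\notin\Omega$. By Duhamel's formula, a.e.\ in $\Omega\times\R^3$ and on $\gamma_+$,
\begin{equation}\label{f:duh}
|f|\leq\exp(-\nu s_b)\sm\,\|Jf\|_{L^\infty}+CD_0/w+\mathcal I .
\end{equation}
For a.e.\ $x\in\partial\Omega$ there is a cone of velocities, of fixed aperture, on which $n\cdot v\geq|v|/C$ and $\e s_b|v|\geq1/C$. Consequently
\begin{equation}\label{f:cone}
\sqrt{2\pi}\int_{n\cdot v>0}\exp(-\nu s_b)\,\mu\,n\cdot v\,dv\leq\varrho<1,
\end{equation}
with $\varrho$ independent of $x$ and of $\e\leq1$. Put $M_1=D_0+\alpha M+C_\alpha M_2$. Applying $J$ to \eqref{f:duh} gives $\|Jf\|_{L^\infty}\leq CM_1$. Then \eqref{f:duh} gives $\langle f,f\rangle^{1/2}\leq CM_1$ a.e., and so $\mathcal I\leq CM_1$ a.e.\ by \eqref{pri:K}. Use this bound in \eqref{f:duh} for $|v|\leq N'$, and use $w\mathcal I\leq CM/\nu$ for $|v|>N'$. We obtain $M\leq C(1+N')^4M_1+CM/N'$. Choose $N'$ large and then $\alpha$ small.
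\end{proof}

As in the $L^6$--$L^\infty$ framework of \cite{EGKM}, we work with the norm
\[
\|f\|_X=\|f\|_6+\e^{1/2}\|f\|_w+\|Jf\|_{L^2(\partial\Omega)} .
\]

\begin{thm}\label{thm:lin}
Let $f\in\E_\infty$ have zero mass, and let $f_*$ be $0$ or $f_0$. Then
\begin{equation}\label{pri:X}
\|f\|_X\leq C\big\{\Lambda(f-f_*)+\|f_*\|_6+|f_*|_\gamma+\e^{3/2}\|\nu^{-1}\T f\|_w+\e^{1/2}\|\D f\|_w\big\}.
\end{equation}
If $\|\nu^{-1}g\|_w+\|r\|_w<\infty$ and $(g,\sm)+\int_{\gamma_-}r\sm\,d\gamma=0$, then the problem $\T f=g$, $\D f=r$ has a unique solution $f\in\E_\infty$ with zero mass.
\end{thm}

\begin{proof}
Let $\Lambda'$ be the expression in braces, and decompose $f-f_*$ by Theorem \ref{thm:coer}. Then
\[
\|f-h\|_6+\e^{-1}\|h\|_2+|f|_\gamma\leq C\Lambda' .
\]
H\"older's inequality gives $M_2\leq C\e^{-1/2}\Lambda'$, so $\|f\|_w\leq C\e^{-1/2}\Lambda'$ by Lemma \ref{lem:infty}. Pointwise in $x$ we have $|f|_\nu\leq|f-h|_\nu+\min\{|h|_\nu,C\|f\|_w\}$. The $L^6$ norm of the minimum is at most $C\|h\|_2^{1/3}\|f\|_w^{2/3}\leq C\Lambda'$. This proves \eqref{pri:X}, and uniqueness follows.

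For existence, fix $\e$ and $\lambda\in(0,1]$, and consider \eqref{pde:tl}. If $t=0$, solve the equation with in-flow data $\sm j+r$. By \eqref{f:cone}, the map $j\mapsto Jf$ is a contraction of $L^\infty(\partial\Omega)$. So \eqref{pde:tl} is solvable for $t=0$ and arbitrary data. For $t\in[0,1]$ we have $\nu-tK=(1-t)\nu+tL\geq0$. The computation leading to \eqref{eq:energy} gives $\lambda(f,f)\leq C_\e D_0\|f\|_w$, and then Lemma \ref{lem:infty} gives $\|f\|_w\leq C_{\e,\lambda}D_0$. The method of continuity yields a solution $f^\lambda$ for $t=1$.

By \eqref{eq:energy} and the compatibility condition, $f^\lambda$ has zero mass. Apply \eqref{pri:X} with $f_*=0$ to the equation $\T f^\lambda=g-\e^{-1}\lambda f^\lambda$. It shows that $f^\lambda$ is bounded in $\E_\infty$ as $\lambda\to0$. Applied to differences, it shows that $f^\lambda$ is Cauchy. The limit is the required solution.
\end{proof}

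\section{$O(\e^{1/2})$ convergence rate in the energy norm}

By \eqref{eq:hilbert}, the truncated expansion satisfies
\begin{equation}\label{eq:res}
\T(f_0+\e\eta_\e f_1)=\Gamma(f_0,f_0)+\e\eta_\e\,v\cdot\nabla f_1+E_\e,\qquad\D(f_0+\e\eta_\e f_1)=m_0,
\end{equation}
where
\[
E_\e=\eta'(\delta/\e)(v\cdot\nabla\delta)f_1-(1-\eta_\e)Lf_1
\]
vanishes in $\Sigma_{2\e}$. From \eqref{eq:hilbert}, \eqref{pri:f1} and \eqref{pri:star} we get
\begin{equation}\label{pri:res}
\|E_\e\|_*\leq C\e^{1/2},\qquad\|\e\eta_\e\,v\cdot\nabla f_1\|_*=o(\e^{1/2}).
\end{equation}
The function $f_1$ need not be bounded, so we first construct a bounded approximate solution. Let $\tilde f_0=f_0$ where $|(u,\theta)|\leq\e^{-1/2}$, and $\tilde f_0=0$ elsewhere. Since $(u,\theta)\in L^6$, we have $\|\tilde f_0-f_0\|_3\leq C\e^{1/2}$.

\begin{lemma}\label{lem:fa}
Let $f_a\in\E_\infty$ be the solution with zero mass of $\T f_a=\Gamma(\tilde f_0,\tilde f_0)$, $\D f_a=m_\e$. Then
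\[
\|f_a\|_X\leq C,\qquad\Lambda(f_a-f_0-\e\eta_\e f_1)+\|f_a-f_0\|_3\leq C\e^{1/2}.
\]
\end{lemma}

\begin{proof}
Since $P\T(f_a-f_0)=0$, the bounds \eqref{pri:Gamma} and \eqref{eq:m} give $\Lambda(f_a-f_0)\leq C$. The first assertion follows from \eqref{pri:X}. The bound on $\Lambda$ follows from \eqref{eq:res}, \eqref{pri:res}, \eqref{eq:m} and
\[
\|\Gamma(\tilde f_0,\tilde f_0)-\Gamma(f_0,f_0)\|_{1/\nu}\leq C\|\tilde f_0-f_0\|_3\|f_0\|_6 .
\]
Theorem \ref{thm:coer} now gives $f_a-f_0=k\sm+W^\sharp+(h+\e\eta_\e f_1)$ with $|k|+\|W\|_6\leq C\e^{1/2}$. The term in parentheses is $O(\e)$ in $\|\cdot\|_2$. It is $O(1)$ in $\|\cdot\|_6$, because all the other terms are. By interpolation it is $O(\e^{1/2})$ in $\|\cdot\|_3$.
\end{proof}

\begin{lemma}[Duality lemma]\label{lem:dual}
For all $g\in\E_2$ and $\Phi\in L^2(\Omega;\R^4)$,
\begin{equation}\label{pri:dual}
\big|(g,\Phi^\flat)-\e^{-1}(\T g,\phi_a)\big|\leq C\e^{1/2}\Lambda(g)[\Phi]_\e .
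\end{equation}
If $g=k\sm+W^\sharp+h$ as in Theorem \ref{thm:coer}, then $(g,\Phi^\flat)$ may be replaced by $\int_\Omega W\cdot\Phi$.
\end{lemma}

\begin{proof}
By density we may assume that $\Phi$ is bounded. Let $\T^*=-v\cdot\nabla+\e^{-1}L$. After the reflection $v\to-v$, Theorem \ref{thm:lin} provides $\phi\in\E_\infty$ with
\[
\T^*\phi=\e\Phi^\flat,\qquad\D\check\phi=0 .
\]
Thus $\phi=\sm J\check\phi$ on $\gamma_+$. By \eqref{eq:green},
\[
\e\B[g,\phi]=(g,\T^*\phi)+\int_{\gamma_+}g\phi\,d\gamma-\int_{\gamma_-}\sm(Jg)\phi\,d\gamma .
\]
Both boundary integrals equal $(2\pi)^{-1/2}\int_{\partial\Omega}Jg\,J\check\phi\,dS$. Since $\phi_a$ has zero trace,
\[
(g,\Phi^\flat)=\e^{-1}(\T g,\phi_a)+\B[g,\phi-\phi_a].
\]
By \eqref{eq:hilbert*},
\[
\T^*(\phi-\phi_a)=\e\eta_\e(v\cdot\nabla\phi_1)^\perp+(1-\eta_\e)(\e\Phi^\flat+L\phi_1)+\eta'(\delta/\e)(v\cdot\nabla\delta)\phi_1 .
\]
Hence \eqref{pri:phi1} and \eqref{pri:star} give $\Lambda(\check\phi-\check\phi_a)\leq C\e^{1/2}[\Phi]_\e$. The bilinear bound of Theorem \ref{thm:coer} proves \eqref{pri:dual}. The last assertion follows from $|(h,\Phi^\flat)|\leq C\e\Lambda(g)\|\Phi\|_2$.
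\end{proof}

\begin{lemma}\label{lem:linearized}
Suppose that $\|\nu^{-1}s\|_w+\|r\|_w<\infty$, $Ps=0$ and $\int_{\gamma_-}r\sm\,d\gamma=0$. Then the problem $\T g-2\Gamma(f_a,g)=s$, $\D g=r$ has a unique solution $g\in\E_\infty$ with zero mass, and
\begin{equation}\label{pri:linearized}
\Lambda(g)+\|g\|_X\leq C\big\{\|s\|_{1/\nu}+\e^{-1/2}|r|_\gamma+\e^{3/2}\|\nu^{-1}s\|_w+\e^{1/2}\|r\|_w\big\}.
\end{equation}
\end{lemma}

\begin{proof}
We complexify the spaces, and apply the preceding estimates to real and imaginary parts. By Lemma \ref{lem:K}, $I-t\K$ is invertible for $t$ outside a discrete subset of $\mathbb C\setminus\{0,1\}$. Fix a path from $0$ to $1$ that avoids this set. Let $t$ lie on the path, and let $g\in\E_\infty$ have zero mass and satisfy
\[
\T g-2t\Gamma(f_a,g)=s,\qquad\D g=r .
\]
Write $\Lambda=\Lambda(g)$, $\Lambda_0=\|s\|_{1/\nu}+\e^{-1/2}|r|_\gamma$ and $g=k\sm+W^\sharp+h$. Since $\Gamma(f_0,\sm)=0$, Theorem \ref{thm:coer} and Lemma \ref{lem:fa} give
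\begin{equation}\label{f:lin}
\|\Gamma(f_a,g)-\Gamma(f_0,W^\sharp)\|_{1/\nu}\leq C\|f_a-f_0\|_3(|k|+\|W\|_6)+C\|f_a\|_w\|h\|_2\leq C\e^{1/2}\Lambda .
\end{equation}
Also $\|\Gamma(f_0,W^\sharp)\|_{1/\nu}\leq C\|W\|_3\leq C\|W\|_2^{1/2}\Lambda^{1/2}$. As $P\T g=0$, we deduce that $\Lambda\leq C(\Lambda_0+\|W\|_2)$.

For the same reason $\e^{-1}(\T g,\phi_a)=(\T g,\eta_\e\phi_1)$. Lemma \ref{lem:dual}, \eqref{f:lin} and \eqref{pri:Kcut} then give
\[
\|W-t\K W\|_2\leq C(\Lambda_0+\e^{1/2}\Lambda).
\]
Thus $\Lambda\leq C\Lambda_0$. Now apply \eqref{pri:X}, and absorb the term $\e^{3/2}\|\nu^{-1}\Gamma(f_a,g)\|_w\leq C\e^{1/2}\|g\|_X$. This proves \eqref{pri:linearized}, uniformly along the path.

The operators $g\mapsto(s,r)$ map the Banach space $\{g\in\E_\infty:(g,\sm)=0,\ P\T g=0\}$ into the space of admissible data. For fixed $\e$ they are uniformly bounded below. By Theorem \ref{thm:lin} the operator is onto for $t=0$, and by the method of continuity it is onto for $t=1$. By uniqueness, real data give a real solution.
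\end{proof}

\begin{thm}\label{thm:exist}
The problem \eqref{pde:f} has a solution $f_\e$ with $F_\e\geq0$, which is unique in the sense of Theorem \ref{thm:1.1}. With $R_\e=f_\e-f_0-\e\eta_\e f_1$,
\begin{equation}\label{pri:half}
\|f_\e\|_X\leq C,\qquad\Lambda(R_\e)+\|f_\e-f_0\|_3\leq C\e^{1/2}.
\end{equation}
\end{thm}

\begin{proof}
Start from $g_0=0$, and use Lemma \ref{lem:linearized} to solve
\[
\T g_{j+1}-2\Gamma(f_a,g_{j+1})=\Gamma(f_a-\tilde f_0,f_a+\tilde f_0)+\Gamma(g_j,g_j),\qquad\D g_{j+1}=\e m_\e J(f_a+g_j).
\]
As long as $\|g_j\|_X\leq1$, the bounds \eqref{pri:Gamma} and \eqref{pri:linearized} and Lemma \ref{lem:fa} give
\begin{gather*}
\Lambda(g_{j+1})+\|g_{j+1}\|_X\leq C(\e^{1/2}+\|g_j\|_X^2),\\
\|g_{j+1}-g_j\|_X\leq C(\e^{1/2}+\|g_j\|_X+\|g_{j-1}\|_X)\|g_j-g_{j-1}\|_X .
\end{gather*}
So $g_j$ converges in $\|\cdot\|_X$, and by the equation also in $\E_\infty$. The limit satisfies $\Lambda(g)+\|g\|_X\leq C\e^{1/2}$. Then $f_\e=f_a+g$ solves \eqref{pde:f} and satisfies \eqref{pri:half}.

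Let $f$ be another solution with $\|f-f_0\|_3+\e\|f\|_w\leq c_0$. The difference $g=f-f_\e$ satisfies
\[
\T g-2\Gamma(f_a,g)=\Gamma(f+f_\e-2f_a,g),\qquad\D g=\e m_\e Jg .
\]
By \eqref{pri:linearized}, $\|g\|_X\leq C(c_0+\e^{1/2})\|g\|_X$. Hence $g=0$ if $c_0$ is small.

For positivity we use, in the spirit of \cite{AN}, that $F=F_\e$ can be negative only at large velocities. Write $Q(F,F)=Q^+(F,F)-\nu_FF$, $F=F_+-F_-$ and $y=F_-/\sm\leq\e|f_\e|$. Since $\e\|f_\e\|_w\leq C\e^{1/2}$, we have $\nu_F\geq\nu/2$ and $1+\e Jf_\e>0$. Thus $F\geq0$ on $\gamma_-$. By \eqref{pri:K}, \eqref{pri:Gamma} and $F_+\leq\mu+\e\sm|f_\e|$,
\[
Q^+(F,F)\geq-Q^+(F_+,F_-)-Q^+(F_-,F_+)\geq-C\sm\,w^{-1}(1+\e^{1/2}\nu)\|y\|_w .
\]
Duhamel's formula gives $wy\leq C(\nu^{-1}+\e^{1/2})\|y\|_w$. But $y\neq0$ only where $\sm\leq C\e^{1/2}$, and on this set $\nu^{-1}$ tends to $0$ uniformly as $\e\to0$. Hence $y=0$.
\end{proof}

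\section{$O(\e)$ convergence rate in $L^2$}

The duality argument produces the integral
\[
I_\e=(\eta_\e^2\,v\cdot\nabla f_1,\phi_1),
\]
which contains second derivatives of $(u,\theta)$. Estimating it with the weights $\delta^{\pm1}$, as in \cite{Xu}, would cost a logarithm. The next lemma shows that its singular part is a divergence.

\begin{lemma}\label{lem:burnett}
We have $|I_\e|\leq C[\Phi]_0$. For fixed $\Phi$, $I_\e\to(v\cdot\nabla f_Q,\phi_1^\perp)$ as $\e\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:hilbert} we may replace $\phi_1$ by $\phi_1^\perp=\hat A:\nabla\psi+\hat B\cdot\nabla\tau$. The last term of $f_1$ in \eqref{eq:f1} then contributes nothing, because $v\sm\in\ker L$. By parity and \eqref{eq:iso},
\[
I_\e=(\eta_\e^2\,v\cdot\nabla f_Q,\phi_1^\perp)-\beta\int_\Omega\eta_\e^2\big(\Delta u\cdot\nabla\tau+2\,\partial_i\partial_j\theta\,\partial_i\psi_j\big).
\]
The first term has the stated bound and limit, since $f_Q\in H^1(\Omega;L^2_\nu)$. In the second term write $\Delta u_i=\partial_j(\partial_ju_i-\partial_iu_j)$, and integrate by parts in $x_j$. By antisymmetry and $\dv\psi=0$, the term equals
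\[
\frac\beta\e\int_\Omega(\eta^2)'(\delta/\e)\,\partial_j\delta\,\big[(\partial_ju_i-\partial_iu_j)\partial_i\tau+2\,\partial_i\theta\,\partial_i\psi_j\big].
\]
The integrand vanishes in $\Sigma_{2\e}$, so \eqref{pri:layer} bounds this by $C[\Phi]_0$. By Lemma \ref{lem:twoscale} it converges to
\[
\beta\int_{\partial\Omega}e_j\big[(\partial_ju_i-\partial_iu_j)\partial_i\tau+2\,\partial_i\theta\,\partial_i\psi_j\big]dS,
\]
which is zero by \eqref{eq:normal}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:1.1}]
In view of Theorem \ref{thm:exist}, only \eqref{pri:1.1} remains. By Theorem \ref{thm:coer} and \eqref{pri:half},
\begin{equation}\label{eq:dec}
R_\e=k_\e\sm+W_\e^\sharp+h_\e,\qquad\|\nabla W_\e\|_2+\e^{-1}\|h_\e\|_2+\e^{-1/2}|R_\e-k_\e\sm|_\gamma\leq C\e^{1/2}.
\end{equation}
By \eqref{eq:res},
\begin{equation}\label{eq:R}
\T R_\e=G_\e-\e\eta_\e\,v\cdot\nabla f_1-E_\e,\qquad G_\e=2\Gamma(f_0,f_\e-f_0)+\Gamma(f_\e-f_0,f_\e-f_0).
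\end{equation}
Insert $f_\e-f_0=k_\e\sm+W_\e^\sharp+h_\e+\e\eta_\e f_1$ into the first term of $G_\e$. Using \eqref{pri:Kcut}, \eqref{eq:dec} and H\"older's inequality, we find
\begin{equation}\label{eq:G}
\frac1\e(G_\e,\eta_\e\phi_1)=\frac1\e\int_\Omega\K W_\e\cdot\Phi+\big(2\Gamma(f_0,f_1),\eta_\e^2\phi_1\big)+O\Big(\big(\e^{1/2}+\e^{-1}\|f_\e-f_0\|_3^2\big)[\Phi]_0\Big).
\end{equation}
The last two terms are $O([\Phi]_0)$ by \eqref{pri:half}. The first two terms of $\T R_\e$ are orthogonal to $\ker L$, so Lemma \ref{lem:dual} reads
\[
\frac1\e\int_\Omega W_\e\cdot\Phi=\frac1\e(G_\e,\eta_\e\phi_1)-I_\e-\frac1{\e^2}(E_\e,\phi_a)+O([\Phi]_\e).
\]
Here $\|E_\e\|_{1/\nu}\leq C\e^{1/2}$, and $\|\phi_a\|_{L^2(\Omega\setminus\Sigma_{2\e})}\leq C\e^{3/2}[\Phi]_0$ by \eqref{pri:phi1}. Together with Lemma \ref{lem:burnett}, this shows that $\Xi_\e=\e^{-1}(I-\K)W_\e$ satisfies
\begin{equation}\label{pri:Xi}
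\Big|\int_\Omega\Xi_\e\cdot\Phi\Big|\leq C[\Phi]_\e\leq C\|\Phi\|_2\qquad\text{for all }\Phi\in L^2(\Omega;\R^4).
\end{equation}
Lemma \ref{lem:K} gives $\|W_\e\|_2\leq C\e$. The mass of $R_\e$ is $O(\e)$, so $|k_\e|\leq C\e$ by \eqref{pri:k}. This proves \eqref{pri:1.1}.
\end{proof}

We record two consequences. By \eqref{pri:f1} and Sobolev's inequality, $\|\e\eta_\e f_1\|_6\leq C\e^{1/2}$, and so $\|h_\e\|_6\leq C$. Interpolation between $L^2$ and $L^6$ gives $\|W_\e\|_3+\|h_\e\|_3\leq C\e^{3/4}$. Hence
\begin{equation}\label{pri:34}
\|f_\e-f_0\|_3+\|G_\e\|_{1/\nu}\leq C\e^{3/4}.
\end{equation}
Also $|f_\e-f_0|_\gamma=|R_\e|_\gamma\leq C\e$. By \eqref{eq:m} and \eqref{pde:f},
\begin{equation}\label{eq:r1}
\e^{-1}\D R_\e\to r_1:=m_1+m_0Jf_0\qquad\text{in }L^2(\gamma_-;d\gamma).
\end{equation}

\section{Slip boundary conditions}

\subsection{The half-space problem}

We use the following result of Bardos, Caflisch and Nicolaenko \cite{BCN}. Let $e$ be a unit vector and $\chi\in L^2_\nu$. There is a solution $Z=Z(z,v)$ of
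\begin{equation}\label{pde:milne}
(v\cdot e)\partial_zZ+LZ=0\quad(z>0),\qquad Z(0,v)=\chi(v)\quad(v\cdot e>0),\qquad\langle(v\cdot e)Z,\sm\rangle=0,
\end{equation}
such that $Z-Z_\infty\in L^2((0,\infty);L^2_\nu)$ for some $Z_\infty\in\ker L$. Denote by $\mathcal M(\chi)=(b,c)$ the coefficients of $Z_\infty$. The flux condition gives $b\cdot e=0$, and hence $\langle(v\cdot e)Z_\infty,Z_\infty\rangle=0$. The energy identity then shows that the solution is unique in this class. So $\mathcal M$ is linear and commutes with the orthogonal maps that fix $e$.

Use an orthonormal frame $(t_1,t_2,e)$. By these symmetries there are absolute constants $\sigma_i$ with
\begin{equation}\label{eq:sigma}
\begin{aligned}
\mathcal M(\hat A_{j3})&=(\sigma_1t_j,0),&\mathcal M(\hat B_j)&=(\sigma_2t_j,0)\qquad(j=1,2),\\
\mathcal M(\hat B_3)&=(0,\sigma_3),&\mathcal M(\tfrac32\hat A_{33})&=(0,\sigma_4).
\end{aligned}
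\end{equation}
Likewise $\mathcal M(\hat A_{12})=0$ and $\mathcal M(\hat A_{11})=\mathcal M(\hat A_{22})=-\frac12\mathcal M(\hat A_{33})$. Since $\dv u=0$, it follows that $\mathcal M(\hat A:\nabla u+\hat B\cdot\nabla\theta)$ is the right-hand side of \eqref{eq:slip}.

\begin{lemma}\label{lem:Z}
Let $Z_\infty=(U_s,\Theta_s)^\sharp$, with $(U_s,\Theta_s)$ as in Definition \ref{def:vw}. There is a function $Z(z,x,v)$ with $Z-Z_\infty\in L^2((0,\infty)\times\partial\Omega;L^2_\nu)$ such that
\[
(v\cdot e)\partial_zZ+LZ=0,\qquad P\big((v\cdot e)Z\big)=0,\qquad\D\big(Z|_{z=0}+f_1\big)=r_1 .
\]
\end{lemma}

\begin{proof}
Fix $x\in\partial\Omega$, and regard $m_\e$ and $r_1$ as functions of all $v\in\R^3$. The function
\[
(1+\e Jf_0)(\mu+\e\sm\,m_\e)=\mu+\e\sm f_0+\e^2\sm\,r_1+O(\e^3)
\]
is a Maxwellian with density $1+\e\rho+O(\e^2)$, velocity $\e u_w$ and temperature $1+\e\theta_w$. Its logarithm is a collision invariant. The coefficient of $\e^2$ in the logarithm shows that $r_1-f_Q\in\ker L$. The coefficients of $\e^2$ in the momentum and the energy show that $r_1-f_Q$ has $(b,c)=(\rho u_w,\ \rho\theta_w+|u_w|^2/3)$.

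Let $Z'$ solve \eqref{pde:milne} with $\chi=\hat A:\nabla u(x)+\hat B\cdot\nabla\theta(x)$. Set $Z=Z'+(r_1-f_Q)+\alpha(x)\sm$, where $\alpha(x)$ is chosen so that the state at infinity is $(U_s,\Theta_s)^\sharp$. In a measurable frame, $Z$ is a combination of finitely many fixed profiles with coefficients in $L^2(\partial\Omega)$. This gives the integrability. By the equation, $P((v\cdot e)Z)$ is independent of $z$. It vanishes, because $U_s\cdot e=0$ implies
\begin{equation}\label{eq:Zinf}
(v\cdot e)Z_\infty=A:(U_s\otimes e)+\Theta_s\,B\cdot e .
\end{equation}
By \eqref{eq:f1}, $Z|_{z=0}+f_1=r_1+\alpha'(x)\sm$ on $\gamma_-$ for some $\alpha'$. The total mass flux of $Z|_{z=0}+f_1$ is zero, and so is the incoming mass flux of $r_1$. Hence $\alpha'=J(Z|_{z=0}+f_1)$, which is the last assertion.
\end{proof}

\subsection{Identification of the limit}

For $\ell\geq2$, let $\mathscr H_\ell$ be the space of functions $H(z,x,v)$ on $(0,\infty)\times\partial\Omega\times\R^3$ that vanish for $z\geq2\ell$ and have finite norm
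\[
\|H\|_{\mathscr H}=\|\nu H\|_\partial+\|(v\cdot e)\partial_zH\|_\partial,\qquad\text{where}\quad\|g\|_\partial^2=\int_{\partial\Omega}\int_0^\infty|g|^2_{1/\nu}\,dz\,dS .
\]
Integrating $|v\cdot e|\,\partial_z(H^2)$ in $z$ gives $|H|_{z=0}|_\gamma\leq C\|H\|_{\mathscr H}$. Set
\[
E[H]=\big((v\cdot e)\partial_z+L\big)\big(H-(1-\eta(z))f_1\big).
\]

\begin{lemma}\label{lem:H}
Fix $\Phi\in L^2(\Omega;\R^4)$. For all $\ell\geq2$ and $H\in\mathscr H_\ell$,
\begin{equation}\label{pri:H}
\begin{aligned}
\limsup_{\e\to0}\Big|\int_\Omega\Xi_\e\cdot\Phi&-(\mathcal G,\phi_1^\perp)+\int_{\partial\Omega}\int_0^\infty\eta(z)\langle E[H],\phi_1\rangle\,dz\,dS\Big|\\
&\leq C\|\Phi\|_2\Big\{\|E[H]\|_\partial+\ell^{3/2}\|PE[H]\|_\partial+\big|r_1-\D(H|_{z=0})\big|_\gamma\Big\},
\end{aligned}
\end{equation}
where $C$ is independent of $\ell$ and $H$.
\end{lemma}

\begin{proof}
Both sides of \eqref{pri:H} are continuous in $H$ for the norm $\|\cdot\|_{\mathscr H}$, among functions supported in $z\leq3\ell$. Any $H\in\mathscr H_\ell$ is the limit, as $\alpha\to0$, of its restrictions to $\{|v\cdot e|>\alpha,\ |v|<1/\alpha\}$. These belong to $H^1((0,\infty);L^2(\partial\Omega;L^2_\nu))$, whose norm is stronger. We may therefore assume that $H$ is a finite sum of products $\zeta(z)\varphi(x)\chi(v)$, with $\zeta\in C_c^\infty([0,3\ell))$, $\varphi\in C_c^\infty(\R^3)$ and $\chi\in L^2_\nu$.

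Such an $H$ is defined for all $x\in\R^3$. Put $H_\e=H(\delta(x)/\e,x,v)$ and $R'_\e=R_\e-\e H_\e\in\E_2$. By \eqref{eq:R},
\[
\T R_\e'=G_\e-\e\eta_\e\,v\cdot\nabla f_1-E_\e'-\e(v\cdot\nabla_xH)_\e,\qquad E_\e'=E_\e+(v\cdot\nabla\delta)(\partial_zH)_\e+LH_\e .
\]
The functions $E_\e'$, $H_\e$ and $(v\cdot\nabla_xH)_\e$ vanish in $\Sigma_{3\ell\e}$. For fixed $H$,
\[
\|H_\e\|_2+\|(v\cdot\nabla_xH)_\e\|_{1/\nu}=O(\e^{1/2}).
\]
Lemma \ref{lem:twoscale}, applied to the coefficients of $f_1$ and $\phi_1$, gives
\begin{equation}\label{f:E}
\begin{gathered}
\e^{-1/2}\|E_\e'\|_{1/\nu}\to\|E[H]\|_\partial,\qquad\e^{-1/2}\|PE_\e'\|_{1/\nu}\to\|PE[H]\|_\partial,\\
\e^{-1}(E_\e',\eta_\e\phi_1)\to\int_{\partial\Omega}\int_0^\infty\eta\,\langle E[H],\phi_1\rangle\,dz\,dS .
\end{gathered}
\end{equation}
By \eqref{pri:star}, \eqref{pri:res}, \eqref{pri:34}, \eqref{eq:r1} and \eqref{f:E}, the quantity $\limsup\e^{-1/2}\Lambda(R_\e')$ is at most $C$ times the expression in braces in \eqref{pri:H}.

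Apply \eqref{pri:dual} to $R'_\e$ and divide by $\e$. Since $(R'_\e,\Phi^\flat)=\int W_\e\cdot\Phi+O(\e^{3/2})$, we obtain
\begin{align*}
\frac1\e\int_\Omega W_\e\cdot\Phi={}&\frac1\e(G_\e,\eta_\e\phi_1)-I_\e-\frac1\e(E_\e',\eta_\e\phi_1)-\frac1{\e^2}(PE_\e',\Psi^\sharp)\\
&-\frac1\e\big((v\cdot\nabla_xH)_\e,\phi_a\big)+O\big(\e^{-1/2}\Lambda(R_\e')\|\Phi\|_2\big)+o(1).
\end{align*}
By \eqref{eq:G}, \eqref{pri:34} and Lemma \ref{lem:burnett}, the first two terms on the right add up to $\e^{-1}\int\K W_\e\cdot\Phi+(\mathcal G,\phi_1^\perp)+o(1)$. The limit of the third is given by \eqref{f:E}. By \eqref{pri:phi1}, the fourth is at most $C\ell^{3/2}\e^{-1/2}\|PE_\e'\|_{1/\nu}\|\Phi\|_2$ in absolute value, and the fifth is $O(\e)$. This proves \eqref{pri:H}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:1.2}]
With $Z$ from Lemma \ref{lem:Z}, take
\[
H=\big(1-\eta(z/\ell)\big)Z+\big(1-\eta(z)\big)f_1\in\mathscr H_\ell .
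\]
Then $\D(H|_{z=0})=r_1$ and $E[H]=-\ell^{-1}\eta'(z/\ell)(v\cdot e)Z$. Hence $PE[H]=0$ and $\|E[H]\|_\partial\leq C\ell^{-1/2}$. On the support of $E[H]$ we have $\eta(z)=1$. Since $Z-Z_\infty$ is square integrable,
\[
-\int_{\partial\Omega}\int_0^\infty\eta\,\langle E[H],\phi_1\rangle\,dz\,dS=\int_{\partial\Omega}\langle(v\cdot e)Z_\infty,\phi_1\rangle\,dS+O(\ell^{-1/2}).
\]
By \eqref{eq:Zinf}, \eqref{eq:iso} and \eqref{eq:normal},
\[
\langle(v\cdot e)Z_\infty,\phi_1\rangle=\nu_*U_s\cdot\partial_e\psi+\kappa_*\Theta_s\,\partial_e\tau .
\]
Letting $\ell\to\infty$ in Lemma \ref{lem:H}, we see that $\int\Xi_\e\cdot\Phi$ converges to the right-hand side of \eqref{eq:vw}. Thus $\Xi_\e$ converges weakly in $L^2$ to $\Xi=(I-\K)V$, where $V=(U,\Theta)$ is the very weak solution.

The convergence is strong. Indeed $\Phi_\e=\Xi_\e-\Xi$ is bounded and tends weakly to $0$, so $[\Phi_\e]_\e\to0$. By \eqref{pri:Xi},
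\[
\|\Phi_\e\|_2^2\leq C[\Phi_\e]_\e-\int_\Omega\Xi\cdot\Phi_\e\to0 .
\]
Lemma \ref{lem:K} now gives $W_\e/\e\to V$ in $L^2$. By \eqref{eq:dec}, $h_\e/\e\to0$. Since $f_\e-f_0$ has zero mass, $k_\e/\e$ converges to some number $k$. Therefore
\begin{equation}\label{eq:limit}
\frac{f_\e-f_0}{\e}\to f_1+V^\sharp+k\sm\qquad\text{in the norm }\|\cdot\|_2 .
\end{equation}

Let $(a_\e,b_\e,c_\e)$ be the coefficients of $Pf_\e$. As $Pf_1$ is a multiple of $\sm$, \eqref{eq:limit} gives $(b_\e,c_\e)=(u,\theta)+\e(U,\Theta)+o(\e)$ in $L^2$. By the definition of $u_\e$ and $\theta_\e$,
\[
u_\e=\frac{b_\e}{1+\e a_\e},\qquad\theta_\e=\frac{c_\e}{1+\e a_\e}-\frac\e3|u_\e|^2 .
\]
By Theorem \ref{thm:1.1}, $\e a_\e\to0$ uniformly and $(a_\e,b_\e,c_\e)\to(\rho,u,\theta)$ in $L^4$. The expansions follow, with $u_1=U-\rho u$ and $\theta_1=\Theta-\rho\theta-|u|^2/3$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:1.3}]
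If $u_w=0$, then $u=0$, $p=0$, $\theta$ is harmonic, and \eqref{a:2} holds. The functions $f_0$ and $f_Q$ are radial in $v$, and $f_1=-\hat B\cdot\nabla\theta+f_Q$. Hence $\mathcal G$ is the sum of a radial function and an odd function of $v$, and $\langle\mathcal G,\hat A\rangle=0$. For $\Phi=(\Phi_1,0)$ the identity \eqref{eq:vw} becomes
\[
\int_\Omega U\cdot\Phi_1=\nu_*\sigma_2\int_{\partial\Omega}\nabla_{\tan}\theta_w\cdot\partial_e\psi\,dS .
\]
This is the very weak form of the stated Stokes problem, and $\e^{-2}\int vF_\e\,dv=b_\e/\e\to U$ in $L^2$. Finally, apply $I-P$ to the limit in \eqref{eq:limit}. The odd part of the result is $-\hat B\cdot\nabla\theta$, which is not zero when $\theta_w$ is not constant.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aoki} K. Aoki, C. Baranger, M. Hattori, S. Kosuge, G. Martal\`o, J. Mathiaud, L. Mieussens, Slip boundary conditions for the compressible Navier--Stokes equations, J. Stat. Phys. 169 (2017).
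\bibitem{AN} L. Arkeryd, A. Nouri, On a Taylor--Couette type bifurcation for the stationary nonlinear Boltzmann equation, J. Stat. Phys. 124 (2006).
\bibitem{BCN} C. Bardos, R. Caflisch, B. Nicolaenko, The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas, Comm. Pure Appl. Math. 39 (1986).
\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations I: formal derivations, J. Stat. Phys. 63 (1991).
\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, The Mathematical Theory of Dilute Gases, Springer, 1994.
\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim, R. Marra, Stationary solutions to the Boltzmann equation in the hydrodynamic limit, Ann. PDE 4 (2018); arXiv:1502.05324.
\bibitem{EGMW} R. Esposito, Y. Guo, R. Marra, L. Wu, Ghost effect from Boltzmann theory, arXiv:2301.09427.
\bibitem{FKV} E. Fabes, C. Kenig, G. Verchota, The Dirichlet problem for the Stokes system on Lipschitz domains, Duke Math. J. 57 (1988).
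\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010).
\bibitem{KLS} C. Kenig, F. Lin, Z. Shen, Convergence rates in $L^2$ for elliptic homogenization problems, Arch. Ration. Mech. Anal. 203 (2012).
\bibitem{Max} J. C. Maxwell, On stresses in rarified gases arising from inequalities of temperature, Phil. Trans. R. Soc. London 170 (1879).
\bibitem{MT} M. Mitrea, M. Taylor, Boundary layer methods for Lipschitz domains in Riemannian manifolds, J. Funct. Anal. 163 (1999).
\bibitem{MW} M. Mitrea, M. Wright, Boundary value problems for the Stokes system in arbitrary Lipschitz domains, Ast\'erisque 344 (2012).
\bibitem{OW1} Z. Ouyang, L. Wu, Diffusive limit of the Boltzmann equation in bounded domains, arXiv:2304.01129.
\bibitem{OW2} Z. Ouyang, L. Wu, Kinetic wedge layers and diffusive limit of neutron transport in polygonal domains, arXiv:2609.00698.
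\bibitem{Shen} Z. Shen, Boundary estimates in elliptic homogenization, Anal. PDE 10 (2017).
\bibitem{Sone} Y. Sone, Molecular Gas Dynamics: Theory, Techniques, and Applications, Birkh\"auser, 2007.
\bibitem{Sus} T. Suslina, Homogenization of the Dirichlet problem for elliptic systems: $L_2$-operator error estimates, Mathematika 59 (2013).
\bibitem{Ver} G. Verchota, Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains, J. Funct. Anal. 59 (1984).
\bibitem{WG} L. Wu, Y. Guo, Geometric correction for diffusive expansion of steady neutron transport equation, Comm. Math. Phys. 336 (2015).
\bibitem{WO} L. Wu, Z. Ouyang, Asymptotic analysis of Boltzmann equation in bounded domains, arXiv:2008.10507.
\bibitem{Xu} Q. Xu, Convergence rates and $W^{1,p}$ estimates in homogenization theory of Stokes systems in Lipschitz domains, J. Differential Equations 263 (2017).
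\end{thebibliography}

\end{document}
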